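\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathbb{I}}
\newcommand{\PN}{\mathbb{P}_N}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\cube}{\{0,1\}^n}
\newcommand{\Proof}[1]{\medskip\noindent{\bf Proof of #1.}\ }

\begin{document}

\title{\bf Distribution-free learning of decision lists and decision trees from data with random attribute noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study PAC learning when each of the $n$ Boolean attributes of a training example is flipped independently with probability $\eta$, and the hypothesis is tested on clean data. Monomials and DNF formulas of bounded width have been known to be learnable in this model since 1988, but the number of examples needed for decision lists and decision trees has remained unknown. We determine it up to a constant factor in the exponent. For trees of rank $r$ and error $\eps$, the logarithm of the optimal sample size has the order
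\[
r\log(en/r)+\log(1/\eps)+(\eta n)^{1/3}\,[r+\log(1/\eps)]^{2/3},
\]
in both the realizable and the agnostic setting. In particular, for fixed $\eta$ and $\eps$, decision lists and trees of polynomial size require $\exp\{\Theta(n^{1/3})\}$ examples.

The estimator is based on a regularized inverse image of a tree under the noise operator. In the realizable setting, we also show that the noise rate need not be known, and give an algorithm whose running time is optimal up to a factor $\log^{2/3}n$ in the exponent. Finally, we prove that DNF formulas of polynomial size can be learned from $\exp\{O(n^{2/3}\log n)\}$ noisy examples.

\vspace{3mm}\noindent
{\bf Keywords}: attribute noise, PAC learning, decision trees, sample complexity, population recovery

\vspace{2mm}\noindent
{\bf AMS (2020) Subject Classification}: Primary 68Q32. Secondary 62C20, 62H30
\end{abstract}

\section{Introduction}\label{sec:intro}

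Errors in the recorded attributes are a common feature of classification data. They are caused by faulty measurements, and they are introduced on purpose when privacy is protected by randomized response. Random errors in the labels are comparatively well understood. For example, the decision lists of Rivest (1987) remain learnable in polynomial time under such errors (Kearns (1998)). Much less is known when the errors affect the attributes.

Specifically, we consider the model of Shackelford and Volper (1988). Let $(X_i,Y_i)$, $i=1,\dots,N$, be independent pairs with an unknown distribution $P$ on $\cube\times\{0,1\}$. One observes $(X_i\oplus E_i,Y_i)$, where $\oplus$ is addition modulo 2 and the coordinates of the vectors $E_i$ are Bernoulli$(\eta)$ variables, independent of each other and of the pairs. The goal is to find a Boolean function $h$ with a small risk on clean data,
\[
R_P(h)=P\{h(X)\neq Y\}.
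\]
Given a class $\calF$, let $N^*(\calF,\eps,\eta)$ be the smallest sample size for which some procedure that knows $\eta$ ensures $R_P(h)\le \min_{f\in\calF}R_P(f)+\eps$ with probability at least $0.99$, for every $P$. This is the {\it agnostic} setting. Let $N(\calF,\eps,\eta)$ be the same quantity when $P$ is {\it realizable}, that is, $R_P(f)=0$ for some $f\in\calF$. The function $h$ need not belong to $\calF$, and nothing is assumed about the distribution of $X$.

Several authors have studied this model. Shackelford and Volper (1988) showed that DNF formulas of bounded width are learnable in polynomial time if $\eta$ is known, and Goldman and Sloan (1995) learned monomials with an unknown $\eta$. Decatur and Gennaro (1995) extended the approach to statistical query algorithms whose queries depend on few attributes. This covers decision lists under the uniform distribution. Bshouty {\it et al.} (2003) also worked under the uniform distribution, while Cheraghchi {\it et al.} (2021) considered unknown and unequal noise rates, for which the target is not identifiable. Recently, Kou {\it et al.} (2026) found the sample complexity of halfspaces with a margin in the related model where attributes are erased. To the best of our knowledge, these results leave open even whether decision lists can be learned from polynomially many examples under an arbitrary distribution and a known, constant noise rate.

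The difficulty is that the risk is a linear functional in an ill-posed inverse problem. Indeed, introduce the operator
\begin{equation}\label{K}
(K_\eta g)(x)=\mathbb{E}\,g(x\oplus E).
\end{equation}
An unbiased estimator of $\mathbb{E}f(X)$ requires the solution $g$ of $K_\eta g=f$, which can be as large as $\exp(c\eta n)$ even for a monomial. One therefore trades variance for bias. Regularized inverse images have been used in this way for the elements of a dictionary in Poisson mixtures (De Canditiis and Pensky (2015)), and for point probabilities in population recovery (Dvir {\it et al.} (2012), Moitra and Saks (2013)). Closest to our work are De {\it et al.} (2020) and Polyanskiy {\it et al.} (2017). They proved that, for fixed $\eta$, estimating the probability of a single point to within $\eps$ takes $\exp\{\Theta(n^{1/3}\log^{2/3}(1/\eps))\}$ observations. Applying their estimator to each leaf of a tree with $s$ leaves gives the exponent $n^{1/3}\log^{2/3}(s/\eps)$, which turns out not to be optimal. Their lower bound does not by itself apply to learning, since monomials are hard to estimate and yet easy to learn.

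In this paper, we find the order of $\log N$ and $\log N^*$ for decision trees, uniformly in the dimension, the rank, the accuracy and the noise rate, provided the latter is bounded away from $1/2$. For the upper bound, we invert the whole tree at once, using a random walk on the tree with complex transition probabilities. The lower bound holds for realizable data and arbitrary hypotheses. For decision lists, it needs only two targets, one monomial and one clause. We then remove the assumption that $\eta$ is known, and obtain a subexponential sample bound for general DNF formulas. For that class, our upper and lower bounds do not match.

The paper proceeds as follows. Section~\ref{sec:est} constructs the estimator. Section~\ref{sec:impl} describes two variants, a faster one and one for an unknown noise rate. Section~\ref{sec:error} states the bounds for decision trees, and Section~\ref{sec:dnf} treats DNF formulas. All proofs are collected in Section~\ref{sec:proofs}.

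\section{The estimator based on inverse images of trees}\label{sec:est}

Throughout, $0\le\eta\le\bar\eta$ for a fixed $\bar\eta<1/2$, and $0<\eps\le 1/100$. Logarithms are natural. Positive constants $c$ and $C$ depend only on $\bar\eta$ and may change from line to line. We write $P\psi=\int\psi\,dP$, and $\PN$ denotes the empirical distribution of the observed pairs. The operator $K_\eta$ acts on the argument $x$ only. It acts on measures by $(K_\eta P)\psi=P(K_\eta\psi)$, so that the observations have distribution $K_\eta P$.

We consider decision trees in which no variable is queried twice on a path. The {\it size} of a tree is its number of leaves. The {\it rank} of a leaf is zero. The rank of an internal node is the larger of the ranks of its children if they differ, and their common rank plus one otherwise (Ehrenfeucht and Haussler (1989)). Let $\calT_r$ and $\calS_s$ be the classes of functions computed by trees of rank at most $r$ and of size at most $s$. The class $\calT_1$ consists of the decision lists.

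In a {\it marking} of a tree, each internal node either is declared {\it plain}, or has one outgoing edge declared {\it light} and the other {\it heavy}. We speak of an $(r,b)$-marking if each path contains at most $r$ light edges and at most $b$ plain nodes. A similar distinction between edges is used for quantum query algorithms by Lin and Lin (2016) and Beigi and Taghavi (2020). Every internal node has a child of smaller rank, so a tree of rank at most $r$ has an $(r,0)$-marking. The converse follows by induction. In such a tree, a leaf is determined by the depths of the light edges on its path. Hence, the size is at most
\begin{equation}\label{dr}
d_r=\sum_{i=0}^r\binom ni\le \min\{(en/r)^r,\ (n+1)^r\},
\end{equation}
where the bound $(en/r)^r$ applies for $1\le r\le n$.

Let $f$ be computed by a tree with an $(r,b)$-marking. Denote the children of an internal node $v$ by $v'$ and $v''$, where the edge to $v'$ is the light one unless $v$ is plain. Let $\xi_v(x)$ be the indicator that the variable queried at $v$ leads to $v'$. For $\alpha\ge0$ and complex $z$, set
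\[
\xi^\alpha_v=(1+2\alpha)\xi_v-\alpha,\qquad
z_v=\begin{cases}1,& v\text{ is plain},\\ z,&\text{otherwise.}\end{cases}
\]
Let $G_v^\alpha$ be the label of $v$ if $v$ is a leaf, and otherwise define
\begin{equation}\label{G}
G_v^\alpha(z,x)=z_v\,\xi_v^\alpha(x)\,G^\alpha_{v'}(z,x)+\big[1-z_v\,\xi_v^\alpha(x)\big]\,G^\alpha_{v''}(z,x).
\end{equation}
Write $G^\alpha$ for the value at the root. If $0\le z\le1$, then $G^0(z,x)$ is the expected output of a walk that follows $x$ but declines each light edge with probability $1-z$.

For $a=\eta/(1-2\eta)$, one has $K_\eta\xi_v^a=\xi_v$. Since $G^\alpha_{v'}$ and $G^\alpha_{v''}$ do not depend on the variable queried at $v$, induction yields
\begin{equation}\label{unbiased}
K_\eta G^a(z,\cdot)=G^0(z,\cdot),\qquad G^0(1,\cdot)=f.
\end{equation}
Thus $G^a(1,\cdot)$ is the exact inverse image of $f$. It may be very large, so we use $G^a(z,\cdot)$ only for $z$ near zero and extrapolate to $z=1$ by a formula of Carleman type (see Aizenberg (1993)).

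Let $\Gamma$ be the circle $|z-2/3|=2/3$, and let $\omega$ be the harmonic measure on $\Gamma$ at the point $z=1$. Given an admissible bias $0<\gamma<1/2$, put
\[
k=r+\log(1/\gamma),\quad L=\log(4^r/\gamma),\quad
\theta=\min\{1,(k/(\eta n))^{1/3}\},\quad I=\{z\in\Gamma:|z|\le\theta\}.
\]
The function $-L+L\,\II(z\in I)/\omega(I)$ has $\omega$-mean zero. Exponentiating the analytic completion of its harmonic extension, we obtain a bounded analytic function $H$ inside $\Gamma$ such that
\begin{equation}\label{H}
H(1)=1,\qquad |H|=e^{-L}\ \text{a.e. on }\Gamma\setminus I,\qquad |H|\le e^{L/\omega(I)}\ \text{a.e. on } I.
\end{equation}
The regularized inverse image of $f$ is
\begin{equation}\label{g}
g_f(x)=\mathrm{Re}\int_I z^r\,G^a(z,x)\,H(z)\,d\omega(z).
\end{equation}
Note that $R_P(f)=P\ell_f$ with $\ell_f(x,y)=y+(1-2y)f(x)$. Accordingly, we take $\gamma=\eps/4$ and define
\begin{equation}\label{fhat}
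\hat f=\arg\min_{f\in\calF}\ \PN\psi_f,\qquad \psi_f(x,y)=y+(1-2y)\,g_f(x).
\end{equation}

\section{Implementation of the estimator}\label{sec:impl}

Formula \eqref{fhat} involves a search over the whole class and uses the value of $\eta$. For realizable data and $\calF=\calT_r$, either requirement can be removed.

To avoid the search, we run the procedure of Ehrenfeucht and Haussler (1989) with estimated probabilities. For a subcube $A\subseteq\cube$ and a label $y$, write $P(A,y)=P(X\in A,\,Y=y)$ and let
\begin{equation}\label{phat}
\hat p(A,y)=N^{-1}\sum_{i=1}^N g_A(X_i\oplus E_i)\,\II(Y_i=y),
\end{equation}
where $g_A$ minimizes $\|g\|_\infty$ subject to $\|K_\eta g-\II_A\|_\infty\le\gamma$. By averaging over the symmetries of $A$, one can take $g_A(x)$ to depend only on the number of fixed coordinates of $A$ at which $x$ is wrong. Hence, $g_A$ is found from a linear program with $O(n)$ variables and constraints.

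\subsection*{Algorithm 1 (known noise rate)}

Set $\gamma=\eps/[4(n+1)^r]$ and return Grow$(\cube,r)$, where Grow$(A,j)$ is defined as follows.
\begin{enumerate}
\item If $\hat p(A,y)\le2\gamma$ for some $y$, return a leaf with the label $1-y$.
\item If $j=0$, fail. Otherwise, run Grow$(A',j-1)$ for the halves $A'$ of $A$ obtained by fixing one free variable, until a call succeeds. If none does, fail.
\item For the successful half $A'$, run Grow$(A\setminus A',j)$. If this call fails, fail. Otherwise, join the two trees by a query to the variable that defines $A'$.
\end{enumerate}

Now suppose that only a bound $\eta\le\eta_1\le\bar\eta$ is available. Put $T_t=K_{(1-e^{-t})/2}$, so that $T_tT_u=T_{t+u}$, and define $t_1$ by $T_{t_1}=K_{\eta_1}$. Denote $R_Q(f,u)=Q(T_u\ell_f)$, the risk of $f$ after noise $T_u$ is added to $Q$. The next procedure attributes as much of the randomness as possible to noise, and then picks the tree that withstands the most noise.

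\subsection*{Algorithm 2 (unknown noise rate)}

\begin{enumerate}
\item Set $\gamma=4^{-r}\eps^2/64$ and construct $\psi_f$ for this $\gamma$ and the rate $\eta_1$. Let $\Psi$ consist of the shifts $(x,y)\mapsto\psi_f(x\oplus e,y)$, where $f\in\calT_r$ and $e\in\cube$.
\item Call a number $t\in[0,t_1]$ and a distribution $Q$ a {\it feasible pair} if $|(T_tQ)\psi-\PN\psi|\le\gamma$ for all $\psi\in\Psi$. Choose a feasible pair $(t^*,Q)$ with the largest $t^*$.
\item Among $f\in\calT_r$ and $u\in[0,t^*]$ with $R_Q(f,u)\le4\gamma$, choose a pair $(\hat f,\hat u)$ with the largest $\hat u$.
\item Return $h(x)=\II\{(T_{\hat u}\hat f)(x)\ge1/2\}$.
\end{enumerate}
Both maxima are taken over compact sets. If either set is empty, the output is arbitrary.

\section{Sample complexity and estimation error}\label{sec:error}

Our bounds are expressed through the function
\begin{equation}\label{B}
B(\eta,k)=k+(\eta n)^{1/3}k^{2/3},
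\end{equation}
which is increasing in $k$ and satisfies $B(\eta,tk)\le tB(\eta,k)$ for $t\ge1$. The main result is the following.

\begin{theorem}\label{th:rank}
Let $1\le r\le n$ and $k=r+\log(1/\eps)$. Then
\[
c\,[\,r\log(en/r)+B(\eta,k)\,]\le\log N(\calT_r,\eps,\eta)\le\log N^*(\calT_r,\eps,\eta)\le C\,[\,r\log(en/r)+B(\eta,k)\,].
\]
The upper bound is attained by the estimator \eqref{fhat}.
\end{theorem}

For decision lists, the exponent has the order $\log(n/\eps)+(\eta n)^{1/3}\log^{2/3}(1/\eps)$. Thus, for fixed $\eps$, polynomially many examples suffice if and only if $\eta=O(n^{-1}\log^3n)$. The proof shows that the superpolynomial term is already needed for a class of two functions, a monomial and a clause. Monomials are learnable in polynomial time by Goldman and Sloan (1995), and so are clauses, by symmetry. Hence, polynomial learnability under attribute noise is not preserved under unions.

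The next statement gives the corresponding answer in terms of size.

\begin{theorem}\label{th:size}
Fix $0<\eta<1/2$. Let $n+1\le s\le2^n$ and $\eps\ge2^{-n}$. Then, up to constant factors that depend only on $\eta$, both $\log N(\calS_s,\eps,\eta)$ and $\log N^*(\calS_s,\eps,\eta)$ are equal to
\[
n^{1/3}\left[\frac{\log s}{\log(en/\log s)}+\log\frac1\eps\right]^{2/3}.
\]
\end{theorem}

In particular, trees of polynomial size have the same exponent as decision lists. The two algorithms of Section~\ref{sec:impl} have the following guarantees.

\begin{theorem}\label{th:time}
Let $P$ be realizable by $\calT_r$, $1\le r\le n$, and let $k'=r\log(n+1)+\log(1/\eps)$. With $N=\lceil\exp\{CB(\eta,k')\}\rceil$ examples, Algorithm 1 returns a tree $h$ of rank at most $r$ with $R_P(h)\le\eps$, with probability at least $0.99$. For rational $\eta$ and $\eps$, its running time is polynomial in $N$ and in their bit lengths.
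\end{theorem}

\begin{theorem}\label{th:unknown}
Let $P$ be realizable by $\calT_r$, $1\le r\le n$, and let $k=r+\log(1/\eps)$. If
\[
\log N\ge C\,[\,r\log(en/r)+B(\eta_1,k)\,],
\]
then, for every $\eta\le\eta_1$, Algorithm 2 returns $h$ with $R_P(h)\le\eps$, with probability at least $0.99$.
\end{theorem}

By Theorem~\ref{th:rank}, the sample size in Theorem~\ref{th:unknown} is needed, up to the value of $C$, even if one knows that $\eta=\eta_1$. For fixed $\eta>0$ and $\eps$, the running time in Theorem~\ref{th:time} exceeds the necessary sample size by at most a factor $O(\log^{2/3}n)$ in the exponent.

\section{Application to learning of DNF formulas}\label{sec:dnf}

Let $\calD_s$ be the class of DNF formulas with at most $s$ terms, of any width. Such formulas can have approximate degree $n^{1-\delta}$ for any $\delta>0$ when $s$ is polynomial in $n$ (Sherstov (2022)). So, estimating their risks through approximating polynomials gives little. We proceed without estimating these risks.

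Let $V$ be the set of distributions $Q$ that are realizable by $\calD_s$ and satisfy $|Q(A,y)-\hat p(A,y)|\le2\gamma$ for all subcubes $A$ and labels $y$. The value of $\gamma$ is specified in the proof. Define
\begin{equation}\label{dnfest}
\hat\phi=\arg\min_{\phi:\,\cube\to[0,1]}\ \max_{Q\in V}\ \mathbb{E}_Q|\phi(X)-Y|,\qquad h=\II(\hat\phi\ge1/2).
\end{equation}

\begin{theorem}\label{th:dnf}
If $\log(s/\eps)\le n$, then the estimator \eqref{dnfest} gives
\[
\log N(\calD_s,\eps,\eta)\le C\,B\big(\eta,\ \sqrt{n\log(s/\eps)}\,\log n\big).
\]
\end{theorem}

For fixed $\eta>0$ and $\eps$ and for polynomial $s$, the exponent is $O(n^{2/3}\log n)$. Since $\calT_1\subseteq\calD_{n+1}$, Theorem~\ref{th:rank} shows that it is at least of order $n^{1/3}$ when $s>n$. We do not know the correct exponent for this class. Theorem~\ref{th:dnf}, like Theorems~\ref{th:rank}, \ref{th:size} and \ref{th:unknown}, concerns only the sample size.

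\section{Proofs}\label{sec:proofs}

The lower bounds rely on two known statements. The second is the bound on the approximate degree of symmetric functions, specialized to thresholds.

\begin{lemma}[Ehrenfeucht {\it et al.} (1989)]\label{lem:vc}
Let $\calF$ have VC dimension $d\ge2$ and let $\eps\le1/8$. Learning $\calF$ from noiseless realizable data, to error $\eps$ with probability $0.99$, requires at least $(d-1)/(32\eps)$ examples.
\end{lemma}

\begin{lemma}[Paturi (1992), de Wolf (2008)]\label{lem:deg}
There is an absolute constant $c_0>0$ with the following property. Let $1\le r\le M/2$ and $2^{-M}\le\delta\le1/3$. If a real polynomial $q$ satisfies $|q(j)-\II(j<r)|\le\delta$ for $j=0,\dots,M$, then $\deg q\ge c_0\sqrt{M[r+\log(1/\delta)]}$.
\end{lemma}

We also need three auxiliary results. The first controls the inverse image.

\begin{lemma}\label{lem:inverse}
If $f$ is computed by a tree with an $(r,b)$-marking, then the function \eqref{g} satisfies
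\[
\|K_\eta g_f-f\|_\infty\le\gamma,\qquad \log\|g_f\|_\infty\le C\,[\,B(\eta,r+\log(1/\gamma))+b\,].
\]
\end{lemma}

\Proof{Lemma \ref{lem:inverse}}
On $\Gamma$, one has $\mathrm{Re}\,z=3|z|^2/4$, so $|1-tz|^2=1+(t^2-3t/2)|z|^2$ for real $t$. Using $\sqrt{1+u}\le1+u/2$, we obtain
\[
|1-tz|+\frac{|t|\,|z|^2}{4}\le1+\Big(\frac{t^2}{2}-\frac{3t}{4}+\frac{|t|}{4}\Big)|z|^2 .
\]
The two possible values of $t=\xi_v^\alpha$ are $1+\alpha$ and $-\alpha$. For them, the expression in parentheses equals $\alpha(1+\alpha)/2$ and $\alpha+\alpha^2/2$, respectively. Therefore,
\begin{equation}\label{step}
|1-tz|+|tz|\cdot\frac{|z|}{4}\le\Lambda:=1+\alpha(1+\alpha)|z|^2,\qquad |t|+|1-t|=1+2\alpha .
\end{equation}
Suppose that the subtree at $v$ has depth at most $m$ and that its marking is an $(r',b')$-marking. We claim that, for $z\in\Gamma\setminus\{0\}$,
\[
|G_v^\alpha(z,x)|\le\Lambda^m\,(4/|z|)^{r'}(1+2\alpha)^{b'} .
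\]
This holds at a leaf because $4/|z|\ge3$. At a plain node, both subtrees have $(r',b'-1)$-markings, and the claim follows from \eqref{G} and the second relation in \eqref{step}. At any other node, the subtree at $v'$ has an $(r'-1,b')$-marking, and the claim follows from the first relation. At the root, we obtain
\begin{equation}\label{Gbound}
|z^rG^\alpha(z,x)|\le4^r(1+2\alpha)^b\exp\{\alpha(1+\alpha)n|z|^2\},\qquad z\in\Gamma.
\end{equation}

The function $z^rG^0(z,x)H(z)$ is bounded and analytic inside $\Gamma$, and equals $f(x)$ at $z=1$. Hence, $f(x)$ is its integral with respect to $\omega$. By \eqref{unbiased}, \eqref{H} and \eqref{Gbound} with $\alpha=0$,
\[
|f(x)-K_\eta g_f(x)|\le\int_{\Gamma\setminus I}|z^rG^0(z,x)H(z)|\,d\omega\le4^re^{-L}=\gamma .
\]
The Poisson kernel of $\Gamma$ at $z=1$ is at least $1/3$, the arc $I$ has length at least $2\theta$, and $\Gamma$ has length $4\pi/3$. Thus $\omega(I)\ge\theta/(2\pi)$. Since $L\le2k$, inequality \eqref{Gbound} with $\alpha=a$ gives
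\[
\log\|g_f\|_\infty\le r\log4+b\log(1+2a)+a(1+a)n\theta^2+4\pi k/\theta .
\]
It remains to note that $a(1+a)\le C\eta$, and that both $\eta n\theta^2$ and $k/\theta$ are at most $B(\eta,k)$.

\medskip
The second result shows that noise nearly annihilates a measure with many vanishing moments. Its proof follows the argument of De {\it et al.} (2020), which goes back to Borwein and Erd\'elyi (1997).

\begin{lemma}\label{lem:contract}
Let $1\le D\le M\le m$. Let $\sigma_0,\dots,\sigma_M$ be real numbers such that $\sum_j|\sigma_j|=2$ and $\sum_j\sigma_jq(j)=0$ for all polynomials $q$ of degree less than $D$. Let $\sigma$ be the signed measure on $\{0,1\}^m$ that spreads the mass $\sigma_j$ uniformly over the points of weight $j$. Then
\[
\|K_\eta\sigma\|_1\le2\sqrt{m+1}\,\exp\big(-c\min\{D,\ \eta mD^2/M^2\}\big).
\]
\end{lemma}

\Proof{Lemma \ref{lem:contract}}
Put $p(\zeta)=\sum_j\sigma_j\zeta^j$ and $\varphi_0=D/(e^2M)$. Expanding $e^{ij\varphi}$ by Taylor's formula, we find that
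\[
|p(e^{i\varphi})|\le2(M|\varphi|)^D/D!\le2e^{-D},\qquad|\varphi|\le\varphi_0 .
\]
The measure $K_\eta\sigma$ is also uniform on each weight level, and its masses on the levels have the generating function
\[
F(w)=(1-\eta+\eta w)^m\,p(\zeta),\qquad \zeta=\frac{\eta+(1-\eta)w}{1-\eta+\eta w}.
\]
If $|w|=1$, then $|\zeta|=1$ and
\[
|1-\zeta|=\frac{(1-2\eta)|1-w|}{|1-\eta+\eta w|}\le|1-w|,\qquad|1-\eta+\eta w|^2=1-\eta(1-\eta)|1-w|^2 .
\]
If $|\arg\zeta|\le\varphi_0$, then $|F(w)|\le2e^{-D}$. Otherwise, $|1-w|\ge2\varphi_0/\pi$ and $|F(w)|\le2\exp(-\eta m\varphi_0^2/\pi^2)$. By the Cauchy--Schwarz inequality and Parseval's identity, $\|K_\eta\sigma\|_1\le\sqrt{m+1}\max_{|w|=1}|F(w)|$, which completes the proof.

\medskip
The third result says that doubling the noise cannot sharply increase the risk of a tree of small rank.

\begin{lemma}\label{lem:double}
If $f\in\calT_r$ and $0\le u\le u'\le2u$, then $R_Q(f,u')\le2^r\sqrt{R_Q(f,u)}$ for every distribution $Q$.
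\end{lemma}

\Proof{Lemma \ref{lem:double}}
We may assume that $u>0$. The flip probabilities $p$ and $p'$ of $T_u$ and $T_{u'}$ satisfy $p\le p'\le2p(1-p)$. Fix $x$ and an $(r,0)$-marking. Let $\pi$ and $\pi'$ be the distributions of the leaf reached by the noisy version of $x$ under the two rates. We claim that
\begin{equation}\label{chi}
S:=\sum_{\text{leaves }l}\pi'(l)^2/\pi(l)\le4^r .
\end{equation}
For a single leaf, $S=1$. Otherwise, $S=\alpha S_{\rm heavy}+\beta S_{\rm light}$, where the last two sums refer to the subtrees of the root. By induction, it suffices to check that $\alpha+\beta/4\le1$. If $x$ points along the heavy edge, then
\[
\alpha=(1-p')^2/(1-p)\le1-p',\qquad\beta=(p')^2/p\le2p'.
\]
If $x$ points along the light edge, then
\[
\alpha=(p')^2/p\le4p(1-p)^2\le16/27,\qquad\beta=(1-p')^2/(1-p)\le1 .
\]
This proves \eqref{chi}. By the Cauchy--Schwarz inequality, $T_{u'}\ell_f\le2^r\sqrt{T_u\ell_f}$ at every point. Now integrate with respect to $Q$ and apply Jensen's inequality.

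\Proof{Theorem \ref{th:rank}}
{\it Upper bound.} Let $\Psi$ be a finite family of functions bounded by $U$. By Hoeffding's inequality, if $N\ge2U^2\gamma^{-2}\log(200|\Psi|)$, then, with probability at least $0.99$,
\begin{equation}\label{hoeff}
\max_{\psi\in\Psi}|\PN\psi-P(K_\eta\psi)|\le\gamma .
\end{equation}
Suppose that all members of $\calF$ have $(r,b)$-markings, and take $\Psi=\{\psi_f:f\in\calF\}$ and $\gamma=\eps/4$. By Lemma~\ref{lem:inverse} and \eqref{hoeff}, $|\PN\psi_f-R_P(f)|\le\eps/2$ for all $f\in\calF$, so the excess risk of \eqref{fhat} is at most $\eps$. Consequently,
\begin{equation}\label{general}
\log N^*(\calF,\eps,\eta)\le C\,[\,B(\eta,r+\log(1/\eps))+b+\log\log(200|\calF|)\,].
\end{equation}
There are at most $(8n)^s$ trees of size at most $s$. By \eqref{dr}, $\log\log(200|\calT_r|)\le Cr\log(en/r)$, and the upper bound follows with $b=0$.

\smallskip
{\it Lower bound.} Write $N=N(\calT_r,\eps,\eta)$. Consider the tree that reads the coordinates in order and stops once it has seen $r$ ones. It has rank at most $r$ and sends the $d_r$ points of weight at most $r$ to distinct leaves. So, $\calT_r$ has VC dimension at least $d_r\ge\max\{(n/r)^r,2^r\}$. A learner with noiseless data can add the noise itself. Hence, Lemma~\ref{lem:vc} gives $N\ge d_r/(64\eps)$, and
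\begin{equation}\label{easy}
\log N\ge c\,[\,r\log(en/r)+k\,].
\end{equation}
This is sufficient if $\eta n<24k$. Assume therefore that $\eta n\ge24k$, and put
\[
m=\lfloor n/2\rfloor,\qquad M=\lceil(\eta m)^{2/3}k^{1/3}\rceil,\qquad D=\lceil c_0\sqrt{Mk/2}\,\rceil .
\]
Since $\eta m\ge8k$, we have $4k\le M\le m$. Thus Lemma~\ref{lem:deg} applies with $\delta=2\eps$, and $r+\log(1/\delta)\ge k/2$. It shows that the function $\II(j<r)$ on $\{0,\dots,M\}$ is at uniform distance greater than $2\eps$ from the polynomials of degree less than $D$. In particular, $D\le M$. By linear programming duality, there exist $\sigma_0,\dots,\sigma_M$ as in Lemma~\ref{lem:contract} with
\begin{equation}\label{mass}
\sum_{j<r}\sigma_j>4\eps .
\end{equation}
Both $D$ and $\eta mD^2/M^2$ are at least $c(\eta n)^{1/3}k^{2/3}$. Hence, Lemma~\ref{lem:contract} yields
\begin{equation}\label{small}
\|K_\eta\sigma\|_1\le2\sqrt n\,\exp\{-c(\eta n)^{1/3}k^{2/3}\}.
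\end{equation}

As $\sum_j\sigma_j=0$, we can write $\sigma=\mu_1-\mu_0$, where $\mu_1$ and $\mu_0$ are probability measures with disjoint supports. Let $S$ be the set of points of weight less than $r$ in the support of $\mu_1$. Then $\mu_0(S)=0$ and, by \eqref{mass}, $\beta:=\mu_1(S)>4\eps$. Let $\nu$ be $\mu_1$ conditioned on $S$.

Split $x$ into two blocks $x',x''\in\{0,1\}^m$, setting the remaining coordinate, if any, to zero. Define two distributions of $(x',x'',y)$ by
\[
P_1=\tfrac12\,\mu_1\otimes\nu\otimes\delta_1+\tfrac12\,\nu\otimes\mu_0\otimes\delta_0,\qquad
P_0=\tfrac12\,\mu_0\otimes\nu\otimes\delta_1+\tfrac12\,\nu\otimes\mu_1\otimes\delta_0 .
\]
(Kou {\it et al.} (2026) use a similar exchange of two laws between the labels for halfspaces.) These distributions are realized by
\[
f_1(x)=\II(x''\in S)\qquad\text{and}\qquad f_0(x)=\II(x'\notin S),
\]
respectively. Both functions belong to $\calT_r$, by the tree described above. If $r=1$, then $S=\{0\}$, so that $f_1$ is a monomial and $f_0$ is a clause.

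Since $\mu_1\ge\beta\nu$, one has $P_y\ge(\beta/2)\,\nu\otimes\nu\otimes\delta_y$ for $y=0,1$. Therefore, every $h$ satisfies
\[
R_{P_0}(h)+R_{P_1}(h)\ge\beta/2>2\eps .
\]
A successful learner thus distinguishes $K_\eta P_0$ from $K_\eta P_1$ with error probabilities at most $0.01$. On the other hand, the total variation distance between these distributions is $\|K_\eta\sigma\|_1/2$. It follows that $N\|K_\eta\sigma\|_1/2\ge0.98$, and \eqref{small} gives
\[
\log N\ge c(\eta n)^{1/3}k^{2/3}-\log n .
\]
By \eqref{easy}, $\log n\le C\log N$. Combining the last two inequalities with \eqref{easy} proves the lower bound.

\Proof{Theorem \ref{th:size}}
In this proof, the constants depend on $\eta$. Put $\lambda=\log s$, $t=n/\lambda>1$ and $\rho=\lambda/\log(et)$.

For the upper bound, let $\kappa=2t^{1/6}$. Consider a node whose subtree has $s_v$ leaves. If one of its children has at most $s_v/\kappa$ leaves, declare the edge to that child light. Otherwise, declare the node plain. The number of leaves decreases by a factor of at least $\kappa$ along a light edge, and is multiplied by at most $1-1/\kappa$ at a plain node. We obtain an $(r,b)$-marking with
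\[
r\le\lambda/\log\kappa\le6\rho,\qquad b\le\kappa\lambda=2nt^{-5/6}\le Cn\,[t\log(et)]^{-2/3}=Cn^{1/3}\rho^{2/3}.
\]
Moreover, $\log\log(200|\calS_s|)\le C\lambda\le Cn^{1/3}\rho^{2/3}$ and $\rho+\log(1/\eps)\le2n$. The bound now follows from \eqref{general}.

For the lower bound, take $r=\max\{1,\lfloor\rho/4\rfloor\}\ge\rho/8$. If $r=1$, then $d_r=n+1\le s$. Otherwise, since $r\log(en/r)$ is increasing for $r\le n$,
\[
\log d_r\le\frac\rho4\log\frac{4en}{\rho}=\frac\lambda4\cdot\frac{\log[4et\log(et)]}{\log(et)}\le\frac{2+\log4}{4}\,\lambda\le\lambda .
\]
In both cases, $\calT_r\subseteq\calS_s$, and Theorem~\ref{th:rank} applies.

\Proof{Theorem \ref{th:time}}
The indicator of a subcube has rank at most one. By Lemma~\ref{lem:inverse} and \eqref{hoeff}, applied to $2\cdot3^n$ functions, a sample of size $\exp\{CB(\eta,\log(n/\gamma))\}$ ensures that
\begin{equation}\label{cubes}
|\hat p(A,y)-P(A,y)|\le2\gamma\quad\text{for all }A\text{ and }y,
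\end{equation}
with probability at least $0.99$. In Algorithm 1, $\log(n/\gamma)\le Ck'$. Assume that \eqref{cubes} holds, and let $f^*\in\calT_r$ have zero risk.

We show, by induction on the number of free variables, that Grow$(A,j)$ succeeds whenever the restriction of $f^*$ to $A$ has rank at most $j$. If this restriction is constant, then Step 1 succeeds. Otherwise, $j\ge1$ and the restriction to some half of $A$ has rank at most $j-1$, so Step 2, if it is reached, finds a successful half $A'$. A restriction does not increase the rank, so the call on $A\setminus A'$ succeeds as well.

The output has rank at most $r$ and at most $(n+1)^r$ leaves. Each leaf contributes at most $4\gamma$ to the risk, so $R_P(h)\le\eps$. Finally, let $J(m,j)$ be the largest number of calls when there are $m$ free variables. Then $J(0,j)=J(m,0)=1$ and
\[
J(m,j)\le1+2m\,J(m-1,j-1)+J(m-1,j).
\]
By induction, $J(m,j)\le(m+1)^{2j}$. Each call requires the solution of one linear program of size $O(n)$ and one pass over the data.

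\Proof{Theorem \ref{th:unknown}}
Define $t_0\le t_1$ by $T_{t_0}=K_\eta$. Observe that $|\Psi|\le2^n|\calT_r|$ and $r+\log(1/\gamma)\le Ck$. By Lemma~\ref{lem:inverse} and \eqref{hoeff}, the pair $(t_0,P)$ is feasible with probability at least $0.99$. On this event, $u_0:=t^*-t_0\ge0$.

For $f\in\calT_r$, the function $T_{t_1-t_0}\psi_f$ lies in the convex hull of $\Psi$. Since both $(t_0,P)$ and $(t^*,Q)$ are feasible,
\[
|(T_{u_0}Q-P)(T_{t_1}\psi_f)|=|(T_{t^*}Q-T_{t_0}P)(T_{t_1-t_0}\psi_f)|\le2\gamma .
\]
As $\|T_{t_1}\psi_f-\ell_f\|_\infty\le\gamma$, we obtain $|(T_{u_0}Q-P)\ell_f|\le4\gamma$. The class $\calT_r$ is invariant under shifts, so $T_u\ell_f$ is a convex combination of the functions $\ell_{f'}$ with $f'\in\calT_r$. Consequently,
\begin{equation}\label{transfer}
|R_Q(f,u_0+u)-R_P(f,u)|\le4\gamma\qquad\text{for all }f\in\calT_r\text{ and }u\ge0 .
\end{equation}
Taking $u=0$ and the target $f^*$ in \eqref{transfer}, we see that $R_Q(f^*,u_0)\le4\gamma$. Hence, Step 3 yields $\hat u\ge u_0$, and Lemma~\ref{lem:double} applies with $u=\hat u$ and $u'=\hat u+u_0$.

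If $h(x)\ne y$, then $T_{\hat u}\ell_{\hat f}(x,y)\ge1/2$. Using this fact, \eqref{transfer} and Lemma~\ref{lem:double}, we conclude that
\[
R_P(h)\le2R_P(\hat f,\hat u)\le2R_Q(\hat f,\hat u+u_0)+8\gamma\le2^{r+1}\sqrt{4\gamma}+8\gamma\le\eps .
\]

\Proof{Theorem \ref{th:dnf}}
Put
\[
\delta=\eps/8,\qquad w=\big\lceil\sqrt{n\log(s/\delta)}\,\big\rceil,\qquad
\gamma=\frac{\delta}{4(n+1)^{2w}(2n+1)^w}.
\]
Then $\log(n/\gamma)\le C\sqrt{n\log(s/\eps)}\log n$. By \eqref{cubes}, the stated sample size ensures that $P\in V$ with probability at least $0.99$. The set $V$ is a finite union of polytopes, and any two members of its convex hull differ by at most $4\gamma$ on each pair $(A,y)$.

We prove that, for each $\bar Q$ in this convex hull, there is a Boolean function $h_0$ with $R_{\bar Q}(h_0)\le3\delta$. The loss in \eqref{dnfest} is affine in $\phi$ and in $Q$, so the minimax theorem then gives $\mathbb{E}_Q|\hat\phi(X)-Y|\le3\delta$ for all $Q\in V$. Rounding at most doubles the loss, whence $R_P(h)\le6\delta\le\eps$.

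Write $\bar Q=\sum_j\pi_jQ_j$, where $Q_j\in V$ is realized by a formula $f_j$ with at most $s$ terms. We apply a weighted version of the decomposition of Bshouty (1996) to all these formulas simultaneously. Call a term {\it wide on a subcube} $A$ if it does not vanish identically on $A$ and has more than $w$ literals on the free variables of $A$. Let
\[
W(A)=\sum_j\pi_j\cdot\#\{\text{terms of }f_j\text{ that are wide on }A\},
\]
so that $W(\cube)\le s$. Grow a tree from the root, making $A$ a leaf as soon as $W(A)\le\delta$. If $W(A)>\delta$, then some literal on a free variable occurs in wide terms of total weight at least $wW(A)/(2n)$. Query its variable, and declare light the edge on which this literal is false.

The quantity $W$ never increases along a path, and it is multiplied by at most $e^{-w/(2n)}$ along a light edge. Since $se^{-w^2/n}\le\delta$, each path has at most $2w$ light edges. By \eqref{dr}, there are at most $(n+1)^{2w}$ leaves.

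Consider the subcubes $A\cap\tau$, where $A$ is a leaf and $\tau$ is a term with at most $w$ literals. There are at most $(n+1)^{2w}(2n+1)^w$ of them. Let $h_0$ be the indicator of the union of those for which $\bar Q(A\cap\tau,0)\le4\gamma$. By the choice of $\gamma$,
\[
\bar Q\{h_0(X)=1,\ Y=0\}\le\delta .
\]
Now suppose that $f_j$ has no wide term on a leaf $A$, and let $x\in A$ satisfy $f_j(x)=1$. Then $x$ lies in a subcube $A\cap\tau$ of the above form on which $f_j=1$. Hence, $Q_j(A\cap\tau,0)=0$, so that $\bar Q(A\cap\tau,0)\le4\gamma$ and $h_0(x)=1$. Summing over the leaves, we obtain
\begin{align*}
\bar Q\{h_0(X)=0,\ Y=1\}&\le\sum_A\sum_j\pi_j\,Q_j(A,1)\,\II(f_j\text{ has a wide term on }A)\\
&\le\sum_A\big[\bar Q(A,1)+4\gamma\big]\,W(A)\le\delta(1+\delta).
\end{align*}
Thus $R_{\bar Q}(h_0)\le3\delta$, as required.

\begin{thebibliography}{99}

\bibitem{aiz} Aizenberg, L. (1993). {\it Carleman's Formulas in Complex Analysis}. Kluwer, Dordrecht.

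\bibitem{bt} Beigi, S., Taghavi, L. (2020). Quantum speedup based on classical decision trees. {\it Quantum}, {\bf 4}, 241.

\bibitem{be} Borwein, P., Erd\'elyi, T. (1997). Littlewood-type problems on subarcs of the unit circle. {\it Indiana Univ. Math. J.}, {\bf 46}, 1323--1346.

\bibitem{bsh} Bshouty, N. H. (1996). A subexponential exact learning algorithm for DNF using equivalence queries. {\it Inform. Process. Lett.}, {\bf 59}, 37--39.

\bibitem{bjt} Bshouty, N. H., Jackson, J. C., Tamon, C. (2003). Uniform-distribution attribute noise learnability. {\it Inform. and Comput.}, {\bf 187}, 277--290.

\bibitem{cgjwx} Cheraghchi, M., Grigorescu, E., Juba, B., Wimmer, K., Xie, N. (2021). List learning with attribute noise. {\it Proc. AISTATS}. arXiv:2006.06850.

\bibitem{dos} De, A., O'Donnell, R., Servedio, R. A. (2020). Sharp bounds for population recovery. {\it Theory Comput.}, {\bf 16}. arXiv:1703.01474.

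\bibitem{dcp} De Canditiis, D., Pensky, M. (2015). Estimation of delta-contaminated density of the random intensity of Poisson data. arXiv:1509.00500.

\bibitem{dg} Decatur, S. E., Gennaro, R. (1995). On learning from noisy and incomplete examples. {\it Proc. COLT}, 353--360.

\bibitem{dw} de Wolf, R. (2008). A note on quantum algorithms and the minimal degree of $\eps$-error polynomials for symmetric functions. {\it Quantum Inf. Comput.}, {\bf 8}, 943--950.

\bibitem{drwy} Dvir, Z., Rao, A., Wigderson, A., Yehudayoff, A. (2012). Restriction access. {\it Proc. ITCS}, 19--33.

\bibitem{eh} Ehrenfeucht, A., Haussler, D. (1989). Learning decision trees from random examples. {\it Inform. and Comput.}, {\bf 82}, 231--246.

\bibitem{ehkv} Ehrenfeucht, A., Haussler, D., Kearns, M., Valiant, L. (1989). A general lower bound on the number of examples needed for learning. {\it Inform. and Comput.}, {\bf 82}, 247--261.

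\bibitem{gs} Goldman, S. A., Sloan, R. H. (1995). Can PAC learning algorithms tolerate random attribute noise? {\it Algorithmica}, {\bf 14}, 70--84.

\bibitem{kearns} Kearns, M. (1998). Efficient noise-tolerant learning from statistical queries. {\it J. ACM}, {\bf 45}, 983--1006.

\bibitem{kwm} Kou, Y., Wang, Y., Meka, R. (2026). Learning with erasures. arXiv:2612.39885.

\bibitem{ll} Lin, C. Y.-Y., Lin, H.-H. (2016). Upper bounds on quantum query complexity inspired by the Elitzur--Vaidman bomb tester. {\it Theory Comput.}, {\bf 12}.

\bibitem{ms} Moitra, A., Saks, M. (2013). A polynomial time algorithm for lossy population recovery. {\it Proc. FOCS}, 110--116.

\bibitem{pat} Paturi, R. (1992). On the degree of polynomials that approximate symmetric Boolean functions. {\it Proc. STOC}, 468--474.

\bibitem{psw} Polyanskiy, Y., Suresh, A. T., Wu, Y. (2017). Sample complexity of population recovery. {\it Proc. COLT}.

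\bibitem{riv} Rivest, R. L. (1987). Learning decision lists. {\it Machine Learning}, {\bf 2}, 229--246.

\bibitem{sv} Shackelford, G., Volper, D. (1988). Learning $k$-DNF with noise in the attributes. {\it Proc. COLT}, 97--103.

\bibitem{she} Sherstov, A. A. (2022). The approximate degree of DNF and CNF formulas. {\it Proc. STOC}.

\end{thebibliography}

\end{document}
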